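\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}

\title{Colouring even-hole-free graphs almost optimally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every $\eps>0$, an even-hole-free graph $G$ on $n$ vertices can be coloured in deterministic polynomial time with $(1+\eps)\chi_f(G)+O_\eps(\log n)$ colours, where $\chi_f$ is the fractional chromatic number. It follows that colouring even-hole-free graphs admits a quasi-polynomial time approximation scheme. The best ratio previously known was~2.

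The proof rests on a locality theorem: up to a factor $1+\eps$, the fractional chromatic number of an even-hole-free graph is attained by an induced subgraph that is the union of a bounded number of cliques.
\end{abstract}

\section{Introduction}
\label{sec:intro}

All graphs are finite and simple. A \emph{hole} is an induced cycle of length at least~4, and a graph is \emph{even-hole-free} if all its holes have odd length. We write $\omega(G)$, $\alpha(G)$ and $\chi(G)$ for the clique number, the stability number and the chromatic number of $G$. The \emph{fractional chromatic number} $\chi_f(G)$ is the least total weight that can be put on the stable sets of $G$ so that every vertex is covered with weight at least~1. Every graph satisfies $\omega(G)\leq\chi_f(G)\leq\chi(G)$.

Our main result says that in even-hole-free graphs the second inequality is nearly an equality, and that a colouring showing this can be found efficiently.

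\begin{theo}
\label{th:main}
For every $\eps>0$ there is a constant $C$ such that every even-hole-free graph $G$ on $n\geq 2$ vertices satisfies
\[\chi(G)\leq(1+\eps)\chi_f(G)+C\log n.\]
For fixed $\eps$, a deterministic algorithm computes such a colouring in time polynomial in $n$.
\end{theo}

The additive term matters only when the clique number is logarithmic. In that range an optimal colouring can be found in quasi-polynomial time, which gives the following.

\begin{theo}
\label{th:qptas}
For every fixed $\eps>0$, a deterministic algorithm colours any even-hole-free graph $G$ on $n$ vertices with at most $(1+\eps)\chi(G)$ colours in time $2^{O(\log^{12}n)}$.
\end{theo}

The structural statement behind both theorems is that the need for many colours can always be seen in a bounded number of cliques.

\begin{theo}
\label{th:local}
For every $\eps>0$ there is an integer $m$ with the following property. Every even-hole-free graph $G$ has an induced subgraph $H$ whose vertex set is the union of at most $m$ cliques, and such that $\chi_f(G)\leq(1+\eps)\chi_f(H)$.
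\end{theo}

We now place these results among earlier ones.

\subsection*{Colouring even-hole-free graphs}

Martins and Trotignon~\cite{MT} recently gave a structure theorem for (even hole, triangle)-free graphs. They recall that no such theorem is available for all even-hole-free graphs, and they list efficient colouring among the questions that motivate the study of the class (see also the survey~\cite{V}).

Optimal colourings can be computed in polynomial time in several subclasses. These include the even-hole-free graphs with no diamond~\cite{KMV}, no cap~\cite{CSHV}, no pan~\cite{CCH} or no star cutset~\cite{Le}, and the rings~\cite{MPV}. Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl~\cite{XV} proved the same for even-hole-free graphs of bounded clique number.

For the whole class, the best guarantee that we know of in the literature comes from bisimplicial vertices~\cite{ACHRS,CS}. They yield a colouring with $2\omega(G)-1$ colours, hence a 2-approximation. Even-hole-free graphs also have tree decompositions whose bags have polylogarithmic stability number~\cite{TI}. This solves the maximum stable set problem in quasi-polynomial time, but such decompositions do not solve colouring. Circular-arc graphs have tree decompositions with bags of bounded stability number, and colouring them is NP-hard~\cite{GJMP}.

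\subsection*{Fractional colouring}

The model for Theorem~\ref{th:main} is the theorem of Kahn~\cite{Kahn} that $\chi\leq(1+o(1))\chi_f$ for line graphs of multigraphs. Kahn's proof uses Edmonds' description of the matching polytope. We have no description of the stable set polytope of even-hole-free graphs, and Theorem~\ref{th:local} serves as a substitute. The exact equality $\chi=\lceil\chi_f\rceil$ is known for rings, by the formula of Maffray, Penev and Vu\v skovi\'c~\cite{MPV}, and for some h-perfect graphs~\cite{Ben}.

\subsection*{Method}

The proof has three steps. First, we show that a weighted even-hole-free graph contains, after a cheap deletion, pieces on $O(\omega)$ vertices that attach to the rest almost along a clique. We find them by repeated separation in the style of Lipton and Tarjan~\cite{LT}, using the separators of~\cite{XV}. The local-ratio technique of Bar-Yehuda and Even~\cite{BE} then gives Theorem~\ref{th:local}.

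Second, we study a union of boundedly many cliques. We group its vertices into cells, in the spirit of linear grouping for bin packing~\cite{FL}. We prove that deleting the same proportion of every cell reduces $\chi_f$ by about that proportion. This step uses Ramsey's theorem and the fact, observed in~\cite{MGR}, that two stable sets of an even-hole-free graph induce a forest.

Third, we remove stable sets in small batches, as in~\cite{Kahn}. The multiplicative weights method~\cite{AHK} ensures that each batch meets all cells proportionally.

\subsection*{Limitations}

We obtain neither an exact algorithm nor a polynomial time approximation scheme. The ratio $1+\eps$ is achieved in polynomial time when $\omega(G)$ is at least a suitable multiple of $\log n$, and in quasi-polynomial time otherwise. The constants depend very badly on $\eps$.

\subsection*{Outline of the paper}

Section~\ref{sec:known} lists the known results that we use. Section~\ref{sec:pieces} constructs the pieces, and Section~\ref{sec:local} derives Theorem~\ref{th:local}. Section~\ref{sec:cells} deals with unions of few cliques. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:cons} contains the proof of Theorem~\ref{th:qptas}, two further consequences and some open questions.

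\subsection*{Notations}

We write $[m]=\{1,\dots,m\}$, and $\log$ is the logarithm in base~2. We often identify a set of vertices with the subgraph it induces. For $X\subseteq V(G)$, $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$, and $N[X]=X\cup N(X)$. Two disjoint sets are \emph{anticomplete} if no edge joins them. A \emph{non-edge} is a pair of distinct non-adjacent vertices.

For a function $y$ on $V(G)$, we set $y(X)=\sum_{v\in X}y(v)$, and $\alpha_y(X)$ is the maximum of $y(S)$ over the stable sets $S\subseteq X$. We denote by $\chi_f^{m}(G)$ the maximum of $\chi_f(H)$ over the induced subgraphs $H$ of $G$ whose vertex set is the union of at most $m$ cliques. Thus $\omega(G)\leq\chi_f^m(G)\leq\chi_f(G)$ for all $m\geq1$. All parameters such as $\eps$ are taken rational, and are constants in statements about running time.

\section{Known results}
\label{sec:known}

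\begin{theo}[Chudnovsky and Seymour~\cite{CS}]
\label{th:bisimplicial}
Every non-empty even-hole-free graph has a vertex whose neighbourhood is the union of two cliques.
\end{theo}

Hence, by repeatedly deleting a vertex of minimum degree, we can order the vertices of an even-hole-free graph $G$ so that each has at most $2\omega(G)-2$ earlier neighbours. We call this a \emph{greedy order}. It yields in polynomial time a colouring with fewer than $2\omega(G)$ colours. In particular, $y(V(G))\leq2\omega(G)\alpha_y(G)$ for all $y\geq0$.

\begin{theo}[Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl~\cite{XV}]
\label{th:separator}
There is an integer $d\geq1$ with the following property. If $G$ is even-hole-free and $y\geq0$ is a function on $V(G)$, then there is a set $Z$ of at most $d$ vertices such that every component $D$ of $G\sm N[Z]$ satisfies $y(D)\leq y(V(G))/2$.
\end{theo}

Such a set $Z$ can be found in polynomial time by brute force. The next theorem is needed only for Theorem~\ref{th:qptas}.

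\begin{theo}[Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl~\cite{TI}]
\label{th:treealpha}
There is a constant $c$ such that every even-hole-free graph on $n\geq2$ vertices has a tree decomposition in which every bag has stability number at most $c\log^{10}n$.
\end{theo}

\begin{lemma}
\label{l:folklore}
Let $G$ be an even-hole-free graph on $n\geq1$ vertices.
\begin{enumerate}
\item\label{i:forest} The union of two stable sets of $G$ induces a forest.
\item\label{i:chain} If $Q$ and $Q'$ are cliques, then the sets $N[u]\cap Q'$, for $u\in Q$, form a chain under inclusion.
\item\label{i:cliques} $G$ has at most $n^2$ maximal cliques, and they can be listed in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
A shortest cycle of a bipartite graph is an even hole, which gives~\ref{i:forest}. Two incomparable sets in~\ref{i:chain} would give a hole of length~4. Item~\ref{i:cliques} holds for all graphs with no hole of length~4, see~\cite{Alekseev,Farber,TIAS}.
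\end{proof}

We use two standard facts about $\chi_f$, valid for every non-empty graph. By linear programming duality, $\chi_f(G)$ is the maximum of $y(V(G))/\alpha_y(G)$ over all non-zero $y\geq0$, and some integer-valued $y$ attains it. Also, if $k\geq\chi_f(G)$, then there is a random stable set that contains each vertex with probability exactly $1/k$.

\section{Pieces}
\label{sec:pieces}

A \emph{scattered family} in a graph is a family of pairwise disjoint and pairwise anticomplete non-empty connected sets of vertices. The first two lemmas show that few members of a scattered family have a neighbourhood that is far from being a clique.

\begin{lemma}
\label{l:stable}
Let $T$ be a stable set of an even-hole-free graph $G$, and let $\cP$ be a scattered family in $G\sm T$. If $|N(P)\cap T|\geq2$ for all $P\in\cP$, then $|\cP|\leq3|T|$.
\end{lemma}

\begin{proof}
We may assume that each $P\in\cP$ is a minimal connected set with $|N(P)\cap T|\geq2$. The members of $\cP$ that are single vertices form a stable set. Together with $T$ they induce a forest in which each of them has degree at least~2. So there are at most $|T|$ of them.

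By minimality, every other member is an induced path whose two ends each have exactly one neighbour in $T$. These two neighbours are distinct, and the internal vertices have no neighbour in $T$. So these paths and $T$ induce a subdivision of a loopless multigraph $\Gamma$ on $T$, with one edge for each path. Every edge of $\Gamma$ is subdivided, so every cycle of the subdivision is a hole.

If two cycles of $\Gamma$ share an edge, then two vertices are joined by three internally disjoint paths of the subdivision. Two of these have the same parity and form an even hole. Hence the cycles of $\Gamma$ are edge-disjoint. Each of them uses an edge of a fixed maximal spanning forest, so $\Gamma$ has at most $2|T|$ edges.
\end{proof}

\begin{lemma}
\label{l:bad}
Let $G$ be an even-hole-free graph, $k\geq\omega(G)$ a positive integer, and $0<\delta\leq1$. Let $B\subseteq V(G)$ and let $\cP$ be a scattered family in $G\sm B$. If $N(P)\cap B$ contains at least $\delta k$ pairwise disjoint non-edges for all $P\in\cP$, then
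\[|\cP|\leq\frac{192\,|B|}{\delta^2k}.\]
\end{lemma}

\begin{proof}
Fix a greedy order. Mark each vertex of $B$ independently with probability $\pi=1/(8k)$, and let $T$ be the set of marked vertices with no earlier marked neighbour. Then $T$ is stable and its expected size is at most $\pi|B|$.

Let $P\in\cP$ and $q=\lceil\delta k\rceil\leq k$. Let $Z\subseteq N(P)\cap B$ be the union of $q$ disjoint non-edges. There is a further non-edge between any two of them, since $G$ has no hole of length~4. So $Z$ contains at least $q^2/2$ non-edges.

For a non-edge $uv$ of $Z$, consider the event that $u$ and $v$ are marked, while no other vertex of $Z$ and no earlier neighbour of $u$ or $v$ is marked. It requires at most $6k$ vertices to be unmarked, so its probability is at least $\pi^2(1-6k\pi)=\pi^2/4$. These events are pairwise disjoint, and each implies $|N(P)\cap T|\geq2$. Hence $|N(P)\cap T|\geq2$ holds with probability at least $q^2\pi^2/8\geq\delta^2/512$.

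Taking expectations in Lemma~\ref{l:stable} gives $|\cP|\,\delta^2/512\leq3\pi|B|$, which is the required bound.
\end{proof}

We can now build the pieces. Their size must not depend on how spread out the weights are. We therefore first select a bounded range of weights, and treat all much heavier vertices as the set $B$ of Lemma~\ref{l:bad}.

\begin{lemma}
\label{l:pieces}
For every $0<\delta\leq1$ there is a constant $L$ with the following property. Let $G$ be a non-empty even-hole-free graph, $k\geq\omega(G)$ an integer, and $y$ a positive integer-valued function on $V(G)$. Then we can compute in polynomial time a non-empty scattered family $\cP$, and a partition of the vertices outside $\bigcup\cP$ into two sets $X$ and $B$, such that:
\begin{enumerate}
\item $|P|\leq Lk$ for all $P\in\cP$;
\item for all $P\in\cP$, the set $N(P)\cap B$ is the disjoint union of a clique $K_P$ and a set $F_P$ with $|F_P|\leq2\delta k$;
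\item $y(X)\leq\delta\sum_{P\in\cP}y(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $d$ as in Theorem~\ref{th:separator}, set
\[\eta=\frac{\delta}{12},\qquad D=4+\frac8\eta,\qquad W=\frac{4dD}{\eta},\qquad b=\Bigl\lceil\frac{384W}{\delta^2}\Bigr\rceil.\]
Let $j$ be a positive integer with $(1+\eta)^{-j}\leq\eta$, and set $L=Wb^j$.

\medskip
\noindent{\bf Step 1: choosing a range of weights.}
For $x>0$ let $M(x)=\sum_v\min(y(v),x)$. Let $i$ be the least integer such that $M(b^{i+1})\leq(1+\eta)M(b^i)$. It exists and is non-negative, because $M(x)$ is constant for large $x$ and proportional to $x$ for $x\leq1$. Set $\theta=b^i$ and $\mu=M(\theta)$.

By the minimality of $i$, we have $M(\theta b^{-j})\leq(1+\eta)^{-j}\mu\leq\eta\mu$. So the vertices with $y(v)<\theta b^{-j}$ have total weight at most $\eta\mu$. We put them in $X$.

If $y(v)>2\theta$, then $\min(y(v),b\theta)\leq2(\min(y(v),b\theta)-\theta)$. Hence
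\[\sum_{v:\,y(v)>2\theta}\min(y(v),b\theta)\leq2\bigl(M(b\theta)-M(\theta)\bigr)\leq2\eta\mu.\]
So the vertices with $2\theta<y(v)\leq b\theta$ have total weight at most $2\eta\mu$, and we put them in $X$. Let $B$ be the set of vertices with $y(v)>b\theta$. The same inequality gives $|B|\leq2\eta\mu/(b\theta)$.

The remaining vertices form the set $Y=\{v:\theta b^{-j}\leq y(v)\leq2\theta\}$. The vertices outside $Y$ contribute at most $3\eta\mu$ to the sum $M(\theta)$. Therefore $(1-3\eta)\mu\leq y(Y)\leq2\mu$.

\medskip
\noindent{\bf Step 2: deleting vertices with a heavy neighbourhood.}
Call $u\in Y$ \emph{wide} if $y(N[u]\cap Y)>Dk\theta$. In a greedy order of $G$, the vertex $u$ and its earlier neighbours in $Y$ weigh at most $4k\theta$. So the later neighbours in $Y$ of a wide vertex weigh more than $8k\theta/\eta$.

Each vertex is a later neighbour of fewer than $2k$ vertices. So the weights of the later neighbourhoods in $Y$ sum to at most $2k\,y(Y)\leq4k\mu$. Hence there are at most $\eta\mu/(2\theta)$ wide vertices, and their total weight is at most $\eta\mu$. We move them to $X$.

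\medskip
\noindent{\bf Step 3: splitting.}
As long as what is left of $Y$ has a component of weight more than $Wk\theta$, apply Theorem~\ref{th:separator} to this component and move the separator to $X$. Since no remaining vertex is wide, each separator weighs at most $dDk\theta$.

For $r\geq0$, the split components with weight in the interval $(2^rWk\theta,\,2^{r+1}Wk\theta]$ are pairwise disjoint, because splitting at least halves weights. So the number of splits is at most
\[\sum_{r\geq0}\frac{y(Y)}{2^rWk\theta}\leq\frac{4\mu}{Wk\theta}.\]
The weight moved to $X$ is therefore at most $4dD\mu/W=\eta\mu$.

The components of what is left of $Y$ form a scattered family. Each weighs at most $Wk\theta$, so it has at most $Wb^jk=Lk$ vertices.

\medskip
\noindent{\bf Step 4: discarding components.}
For each component $P$, choose greedily a maximal set of disjoint non-edges in $N(P)\cap B$. If it has fewer than $\delta k$ members, put $P$ in $\cP$. In this case let $F_P$ be the union of these non-edges, and let $K_P$ be the rest of $N(P)\cap B$, which is a clique by maximality. Otherwise move $P$ to $X$. By Lemma~\ref{l:bad}, the weight so moved is at most
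\[\frac{192|B|}{\delta^2k}\cdot Wk\theta\leq\frac{384W}{\delta^2b}\,\eta\mu\leq\eta\mu.\]

In total, $y(X)\leq6\eta\mu=\delta\mu/2$, while $\sum_{P\in\cP}y(P)\geq(1-6\eta)\mu\geq\mu/2$. So $\cP$ is non-empty and all three conditions hold. Every step takes time polynomial in $|V(G)|$ and in the length of the binary encoding of $y$.
\end{proof}

\section{Locality}
\label{sec:local}

We prove Theorem~\ref{th:local} in the following algorithmic form.

\begin{lemma}
\label{l:local}
For every $0<\gamma\leq1$ there is an integer $m$ with the following property. Given a non-empty even-hole-free graph $G$ and a rational function $y\geq0$ on $V(G)$, we can compute in polynomial time a stable set $S$ with
\[y(S)\geq\frac{y(V(G))}{\chi_f^m(G)+\gamma\,\omega(G)}.\]
In particular, $\chi_f(G)\leq\chi_f^m(G)+\gamma\,\omega(G)$.
\end{lemma}

\begin{proof}
Set $\delta=\gamma/9$, let $L$ be given by Lemma~\ref{l:pieces}, and set $m=\lfloor L/\delta^2\rfloor+1$. Let $k=\omega(G)$ and $\kappa=\chi_f^m(G)$. We may assume that $y$ is integer-valued, and we discard the vertices of weight~0.

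We keep $k$ and $\kappa$ fixed and prove the following by induction on $|V|$. For every $V\subseteq V(G)$ and every positive integer-valued $y$ on $V$, we can find a stable set $S\subseteq V$ with $(\kappa+9\delta k)\,y(S)\geq y(V)$. This is trivial if $V=\emptyset$. Otherwise let $\cP$, $X$ and $B$ be given by Lemma~\ref{l:pieces} applied to $G[V]$.

\medskip
\noindent{\bf Trimming the pieces.}
Let $P\in\cP$. Remove cliques of size at least $\delta^2k$ from $P$, one after the other, for as long as possible. This partitions $P$ into a set $P_0$ that is the union of at most $L/\delta^2$ cliques, and a set $P_1$ with $\omega(P_1)<\delta^2k$. Let $I$ be the heaviest class of a greedy colouring of $P_1$ (empty if $P_1$ is empty). We have
\[y(P_0)\leq2k\,\alpha_y(P_0)\qquad\text{and}\qquad y(P_1)\leq2\delta^2k\,y(I).\]
Set $P^*=P_0$ if $\delta\,y(I)\leq\alpha_y(P_0)$, and $P^*=I$ otherwise. Set $a_P=\alpha_y(P^*)$. In both cases, the two inequalities above give
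\begin{equation}
\label{e:trim}
y(P\sm P^*)\leq4\delta k\,a_P.
\end{equation}
Since $y(P^*)\leq2k\,a_P$, it follows that $y(P)\leq3k\,a_P$. Hence
\begin{equation}
\label{e:X}
y(X)\leq3\delta k\sum_{P\in\cP}a_P.
\end{equation}
The set $P^*$ is either stable or of stability number less than $m$. So a maximum weight stable set of any subset of $P^*$ can be computed in polynomial time.

\medskip
\noindent{\bf Charging the neighbours.}
For $P\in\cP$ and $v\in B$, define
\[c_P(v)=\begin{cases}
a_P-\alpha_y(P^*\sm N(v))&\text{if }v\in K_P,\\
a_P&\text{if }v\in F_P,\\
0&\text{otherwise.}
\end{cases}\]
Consider the non-negative function on $P^*\cup K_P$ that equals $y$ on $P^*$ and $c_P$ on $K_P$. As $K_P$ is a clique, every stable set has weight at most $a_P$ for this function.

We claim that $\chi_f(P^*\cup K_P)\leq\kappa$. If $P^*=P_0$, then $P^*\cup K_P$ is the union of at most $m$ cliques. If $P^*=I$, then it is the union of a stable set and a clique. It is then perfect, so its fractional chromatic number is at most $k\leq\kappa$. This proves the claim. By duality $y(P^*)+c_P(K_P)\leq\kappa a_P$, and therefore
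\begin{equation}
\label{e:charge}
y(P^*)+c_P(B)\leq(\kappa+2\delta k)\,a_P.
\end{equation}

\medskip
\noindent{\bf Induction.}
Set $y'=y-\sum_{P\in\cP}c_P$ on $B$. Apply the induction hypothesis to $y'$ and the set of vertices of $B$ where $y'$ is positive. We obtain a stable set $S'\subseteq B$ with $(\kappa+9\delta k)\,y'(S')\geq y'(B)$.

For each $P\in\cP$, add to $S'$ a maximum weight stable set $S_P$ of $P^*\sm N(S')$. The result $S$ is stable because $\cP$ is scattered. We have $y(S_P)\geq a_P-c_P(S')$. Indeed, if $S'$ meets $F_P$ then the right-hand side is at most~0. Otherwise $S'$ has at most one vertex in $N(P)$, this vertex lies in $K_P$, and equality holds. Hence
\[y(S)\geq y'(S')+\sum_{P\in\cP}a_P.\]
On the other hand, \eqref{e:trim}, \eqref{e:X} and~\eqref{e:charge} give
\[y(V)=y'(B)+y(X)+\sum_{P\in\cP}\bigl(y(P\sm P^*)+y(P^*)+c_P(B)\bigr)\leq y'(B)+(\kappa+9\delta k)\sum_{P\in\cP}a_P.\]
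So $(\kappa+9\delta k)\,y(S)\geq y(V)$, which completes the induction.

Each level of the induction makes one recursive call, on fewer vertices and with integer weights that are no larger. So the algorithm runs in polynomial time. The last assertion of the lemma follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Apply Lemma~\ref{l:local} with $\gamma=\min(\eps,1)$, and use $\omega(G)\leq\chi_f^m(G)$.
\end{proof}

\section{Unions of few cliques}
\label{sec:cells}

Let $G$ be an even-hole-free graph on $n$ vertices, with a fixed linear order on $V(G)$ that we use to break ties. Let $m$ and $s$ be positive integers.

Consider a sequence $K_1,\dots,K_m$ of maximal cliques of $G$, not necessarily distinct, and set $Q_i=K_i\sm(K_1\cup\dots\cup K_{i-1})$. For all $i,j\in[m]$, Lemma~\ref{l:folklore} provides a linear order $\prec_{ij}$ on $Q_i$ such that
\[u\prec_{ij}v\quad\text{implies}\quad N[u]\cap Q_j\subseteq N[v]\cap Q_j.\]
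Cut $Q_i$ into $s$ possibly empty intervals of $\prec_{ij}$, each of size at most $\lceil|Q_i|/s\rceil$. We call them the \emph{blocks} of $\prec_{ij}$. A \emph{cell} is a non-empty set obtained by fixing $i$ and intersecting one block of each of the orders $\prec_{i1},\dots,\prec_{im}$. The cells are cliques, they partition $K_1\cup\dots\cup K_m$, and there are at most $ms^m$ of them.

We denote by $\cA_{m,s}(G)$ the set of all cells of all such sequences. By Lemma~\ref{l:folklore}, it has at most $ms^mn^{2m}$ members and can be computed in polynomial time for fixed $m$ and $s$.

\begin{lemma}
\label{l:cells}
For every integer $m\geq1$ and every $0<\gamma\leq1$ there is an integer $s$ such that the following holds with $\eta=\gamma/(ms^m)$. Let $G$ be an even-hole-free graph and $k\geq\max(s,\chi_f(G))$. Let $V'\subseteq V(G)$ and $0\leq p\leq1$ be such that
\[|A\cap V'|\leq p|A|+\eta k\qquad\text{for all }A\in\cA_{m,s}(G).\]
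Then $\chi_f^m(G[V'])\leq(p+3\gamma)k$.
\end{lemma}

\begin{proof}
Set $g=\lceil m/\gamma\rceil$ and $\beta=\gamma/(m(g+1)^m)$. By Ramsey's theorem there is an integer $R$ such that whenever the pairs of $[R]$ are coloured with $4^{m^2}$ colours, some $2m+1$ elements have all their pairs of the same colour. Set $s=\lceil2Rm^2/\beta\rceil$.

Every union of $m$ cliques of $G[V']$ is contained in a set $U=K_1\cup\dots\cup K_m$, where the $K_i$ are maximal cliques of $G$. Fix such a sequence, with its sets $Q_i$, its blocks and its cells. Let $y\geq0$ be a function on $U\cap V'$ with $\alpha_y(U\cap V')\leq1$. By duality, it is enough to prove that $y(U\cap V')\leq(p+3\gamma)k$.

For a cell $A$, let $z_A$ be the maximum of $y$ on $A\cap V'$, rounded down to a multiple of $1/g$. Set $z_A=0$ if $A\cap V'=\emptyset$. Note that $0\leq z_A\leq1$. Define $z$ on all of $U$ by $z(v)=z_A$ for $v\in A$. Since $|U|\leq mk$, we have
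\begin{equation}
\label{e:round}
y(U\cap V')\leq\sum_Az_A|A\cap V'|+\frac{|U|}{g}\leq p\,z(U)+2\gamma k.
\end{equation}

Let $T$ be a random stable subset of $U$ that contains each vertex of $U$ with probability $1/k$. The \emph{profile} of $T$ is the vector $(z(T\cap Q_1),\dots,z(T\cap Q_m))$. There are at most $(g+1)^m$ profiles, and the entries of a profile sum to $z(T)\leq m$. We prove the following.

\medskip
\noindent($\star$) Every profile whose entries sum to more than~1 has probability at most $\beta$.
\medskip

This suffices. Indeed, it implies that the expectation of $z(T)$ is at most $1+m(g+1)^m\beta=1+\gamma$. So $z(U)\leq(1+\gamma)k$, and~\eqref{e:round} gives the lemma.

Suppose that a profile $\sigma$ violates~($\star$), and let $J=\{i\in[m]:\sigma_i>0\}$. A block has at most $2k/s$ vertices, so $T$ meets it with probability at most $2/s$. A stable set meets at most $m^2$ blocks, and $2Rm^2/s\leq\beta$. So we can choose, one after the other, stable sets $T_1,\dots,T_R$ of profile $\sigma$ such that no block meets two of them. In particular they are pairwise disjoint. For $i\in J$, let $t_a^i$ be the unique vertex of $T_a\cap Q_i$.

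Colour each pair $a<b$ by recording, for all $i,j\in J$, whether $t_a^i$ is adjacent to $t_b^j$ and whether $t_a^i\prec_{ij}t_b^i$. By the choice of $R$, after renumbering we may assume that these data are the same for all $1\leq a<b\leq2m+1$. In particular, the sequence $t_1^i,\dots,t_{2m+1}^i$ is monotone for each order $\prec_{ij}$ with $j\in J$.

For distinct $i,j\in J$, write $i\to j$ if $t_a^i$ is adjacent to $t_b^j$ whenever $a<b$. This digraph is acyclic. Indeed, a directed cycle $i_1\to i_2\to\dots\to i_r\to i_1$ with $r\geq2$ would give the cycle
\[t_1^{i_1}\,t_2^{i_2}\,t_1^{i_2}\,t_2^{i_3}\,t_1^{i_3}\cdots t_2^{i_r}\,t_1^{i_r}\,t_2^{i_1}\,t_1^{i_1}\]
in $G[T_1\cup T_2]$, contrary to Lemma~\ref{l:folklore}. So there is an injection $h\colon J\to[m]$ such that $i\to j$ implies $h(i)>h(j)$. For $i\in J$, let $A_i$ be the cell that contains $t_{2h(i)}^i$.

We claim that the cells $A_i$ are pairwise anticomplete. Let $i,j\in J$ with $h(i)>h(j)$. By monotonicity, there is $a\in\{2h(i)-1,\,2h(i)+1\}$ with $t_{2h(i)}^i\prec_{ij}t_a^i$. These two vertices lie in different blocks of $\prec_{ij}$, so all vertices of $A_i$ precede $t_a^i$ in $\prec_{ij}$. Similarly, there is $b\in\{2h(j)-1,\,2h(j)+1\}$ such that all vertices of $A_j$ precede $t_b^j$ in $\prec_{ji}$.

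Suppose that some $u\in A_i$ is adjacent to some $v\in A_j$. Then $t_a^i$ is adjacent to $v$, and hence $t_a^i$ is adjacent to $t_b^j$. Now $a\geq b$, and $a\neq b$ because $T_a$ is stable. So $j\to i$, which contradicts $h(i)>h(j)$. This proves the claim.

For each $i\in J$ we have $z_{A_i}=\sigma_i>0$, so $A_i\cap V'$ contains a vertex $v_i$ with $y(v_i)\geq\sigma_i$. By the claim, the vertices $v_i$ form a stable subset of $U\cap V'$. Its weight is more than~1, a contradiction. This proves~($\star$).
\end{proof}

Excluding holes of length~4 alone would not be enough for Lemma~\ref{l:cells}. Let $G$ be the $(k-1)$-th power of a cycle of length $5k$. It is the union of five cliques, it has no hole of length~4, and $\chi(G)=k$. Its stable sets of size~5 are the $k$ residue classes modulo $k$. Delete one random vertex from each class. For large $k$, with high probability every cell loses a fifth of its vertices, up to an error of $o(k)$. Yet $4k$ vertices remain and the stability number is at most~4, so $\chi_f$ does not decrease.

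\section{Proof of Theorem~\ref{th:main}}
\label{sec:proof}

The next lemma removes $t$ stable sets and lowers the bound on $\chi_f$ by almost $t$.

\begin{lemma}
\label{l:batch}
For every $0<\xi\leq1/16$ there is a constant $C_0$ and an algorithm with the following properties. Its input is an even-hole-free graph $G$ on at most $n$ vertices, where $n\geq2$, and an integer $k\geq\max(\omega(G),C_0\log n)$. In time polynomial in $n$ and $k$, it outputs $t=\lceil\xi k\rceil$ possibly empty stable sets $S_1,\dots,S_t$. If $\chi_f(G)\leq k$, then
\[\chi_f\bigl(G\sm(S_1\cup\dots\cup S_t)\bigr)\leq k-(1-7\xi)t.\]
\end{lemma}

\begin{proof}
We may assume that $G$ is non-empty. Set $\gamma=\xi^2$, let $m$ be given by Lemma~\ref{l:local}, and let $s$ and $\eta$ be given by Lemma~\ref{l:cells}. Set $\cA=\cA_{m,s}(G)$, $\lambda=\eta/2$ and $k'=(1+\gamma)k$. Since $|\cA|\leq ms^mn^{2m}$, we can choose $C_0$ so that
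\[k\geq s,\qquad k\geq1/\xi\qquad\text{and}\qquad k\geq4\eta^{-2}\ln|\cA|.\]

The algorithm keeps a weight $w_A$ for each $A\in\cA$, initially equal to~1. Set $V_0=V(G)$. For $i=1,\dots,t$, do the following.
\begin{itemize}
\item For $v\in V_{i-1}$, set $y(v)=\sum_{A\ni v}w_A$. Let $S_i$ be the stable set given by Lemma~\ref{l:local} for $G[V_{i-1}]$ and $y$ (empty if $V_{i-1}$ is empty). Set $V_i=V_{i-1}\sm S_i$.
\item For each $A\in\cA$, set
\[e_i(A)=\frac{|A\cap V_{i-1}|}{k'}-|A\cap S_i|\]
and multiply $w_A$ by $1+\lambda e_i(A)$.
\end{itemize}
Cells are cliques, so $|e_i(A)|\leq1$ and the weights remain positive. They are rationals of polynomial size, so the running time is polynomial.

Suppose now that $\chi_f(G)\leq k$. By Lemma~\ref{l:local}, $y(S_i)\geq y(V_{i-1})/k'$ at step $i$. This is the same as $\sum_Aw_Ae_i(A)\leq0$. So $\sum_Aw_A$ never increases, and at the end $w_A\leq|\cA|$ for every $A$. Since $\ln(1+x)\geq x-x^2$ for $|x|\leq1/2$, we obtain
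\[\sum_{i=1}^te_i(A)\leq\frac{\ln|\cA|}{\lambda}+\lambda t\leq\eta k.\]
The left-hand side is at least $\frac{t}{k'}|A\cap V_t|-\bigl(|A|-|A\cap V_t|\bigr)$. Hence, with $p=1/(1+t/k')$,
\[|A\cap V_t|\leq p|A|+\eta k\qquad\text{for all }A\in\cA.\]
By Lemma~\ref{l:cells}, $\chi_f^m(G[V_t])\leq(p+3\gamma)k$. By Lemma~\ref{l:local}, $\chi_f(G[V_t])\leq(p+4\gamma)k$.

Finally, we have $\xi k\leq t\leq2\xi k$, and $1/(1+x)\leq1-x+x^2$ for $x\geq0$. Therefore
\[(p+4\gamma)k\leq k-\frac{t}{1+\gamma}+\frac{t^2}{k}+4\xi^2k\leq k-(1-\gamma)t+2\xi t+4\xi t\leq k-(1-7\xi)t.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $\eps\leq1$. Set $\xi=\eps/16$, and let $C_0\geq\xi^{-2}$ be a constant for which Lemma~\ref{l:batch} holds.

For each integer $k_0$ with $\omega(G)\leq k_0\leq2\omega(G)$, we run the following procedure, starting from $H=G$ and $k=k_0$. While $k\geq\max(\omega(H),C_0\log n)$, apply Lemma~\ref{l:batch} to $H$ and $k$, use $S_1,\dots,S_t$ as new colour classes, delete them from $H$, and replace $k$ by $\lceil k-(1-7\xi)t\rceil$. When the loop ends, colour $H$ greedily with at most $2\omega(H)$ new colours. We output the best of the colourings obtained.

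In every iteration $\xi t\geq\xi^2k\geq1$, so $k$ decreases by at least $(1-8\xi)t$. It also remains positive. Hence the running time is polynomial, and the number of colours used in the loop is at most
\[\frac{k_0}{1-8\xi}\leq(1+16\xi)k_0=(1+\eps)k_0.\]

Consider the run with $k_0=\lceil\chi_f(G)\rceil$. By Lemma~\ref{l:batch}, the inequality $\chi_f(H)\leq k$ holds throughout. So the loop ends with $\omega(H)\leq k<C_0\log n$. This run uses at most
\[(1+\eps)(\chi_f(G)+1)+2C_0\log n\]
colours, and the theorem follows with $C=2C_0+2$.
\end{proof}

\section{Consequences}
\label{sec:cons}

\subsection{Approximation schemes}

\begin{proof}[Proof of Theorem~\ref{th:qptas}]
Let $C$ be given by Theorem~\ref{th:main} for $\eps/2$. Compute $\omega(G)$ using Lemma~\ref{l:folklore}. If $\omega(G)\geq(2C/\eps)\log n$, then $C\log n\leq\frac\eps2\chi(G)$. In this case the algorithm of Theorem~\ref{th:main} uses at most $(1+\eps)\chi(G)$ colours.

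Otherwise $\omega(G)=O(\log n)$. Each bag of the tree decomposition of Theorem~\ref{th:treealpha} is covered by $2\omega(G)$ stable sets, so $G$ has treewidth $w=O(\log^{11}n)$. A tree decomposition of width $O(w)$ can be computed in time $2^{O(w)}n^{O(1)}$, see~\cite{RS}. The usual dynamic programming, with at most $2\omega(G)$ colours, then finds an optimal colouring in time $(2\omega(G))^{O(w)}n^{O(1)}=2^{O(\log^{12}n)}$.
\end{proof}

For the fractional chromatic number, polynomial time suffices.

\begin{cor}
For every fixed $\eps>0$, the fractional chromatic number of an even-hole-free graph can be approximated within a factor $1+\eps$ in polynomial time.
\end{cor}

\begin{proof}
By Theorem~\ref{th:local}, it is enough to compute $\chi_f^m(G)$ for a constant $m$. There are at most $n^{2m}$ unions of $m$ maximal cliques. Each has at most $(n+1)^m$ stable sets, so its fractional chromatic number is the value of a linear program of polynomial size.
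\end{proof}

\subsection{Binding functions}

Our results reduce linear bounds on $\chi$ in terms of $\omega$, up to lower order terms, to fractional colourings of graphs of bounded stability number.

\begin{cor}
For every $\eps>0$ there are constants $m$ and $C$ with the following property. Let $c\geq1$, and suppose that $\chi_f(H)\leq c\,\omega(H)$ for all even-hole-free graphs $H$ with $\alpha(H)\leq m$. Then every even-hole-free graph $G$ on $n\geq2$ vertices satisfies $\chi(G)\leq(c+\eps)\,\omega(G)+C\log n$.
\end{cor}

\begin{proof}
We may assume that $\eps\leq1$ and, by Theorem~\ref{th:bisimplicial}, that $c\leq2$. Apply Theorems~\ref{th:main} and~\ref{th:local} with $\eps/6$. A union of $m$ cliques has stability number at most $m$, and $(1+\eps/6)^2c\leq c+\eps$.
\end{proof}

\subsection{Open questions}

The term $\log n$ enters the proof only through the number of cells in Lemma~\ref{l:batch}. Lemmas~\ref{l:local} and~\ref{l:cells} do not depend on $n$, and we expect that the term can be removed.

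\begin{conj}
For every $\eps>0$ there is a constant $C$ such that every even-hole-free graph $G$ satisfies $\chi(G)\leq(1+\eps)\chi_f(G)+C$.
\end{conj}

An algorithmic proof, together with the algorithm of~\cite{XV} for bounded clique number, would turn Theorem~\ref{th:qptas} into a polynomial time approximation scheme.

It would also be interesting to know how $m$ must grow in Theorem~\ref{th:local}. Odd holes show that $m=\Omega(1/\eps)$ is necessary, while our proof gives a bound that is exponential in a power of $1/\eps$. Is a polynomial in $1/\eps$ enough?

\end{document}
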